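# Saturated Clifford modules and canonical bases for Coulomb branches of noncotangent type

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a simply connected semisimple group $G$ and any anomaly-free symplectic representation $M$, we construct a finite-length monoidal abelian category whose simple objects are indexed by Wilson–'t Hooft charges. No invariant polarization of $M$ is required. The matter Koszul complex is replaced by modules over locally defined Clifford algebras on the affine Grassmannian. We prove that these algebras glue, compatibly with convolution, exactly when the anomaly vanishes. The simple objects arise by reflexive saturation and a local-cohomology correction. Their classes form a basis with nonnegative structure constants in an algebra of difference operators. For $M=N\oplus N^*$ we recover the quantized K-theoretic Coulomb branch and its Cautis–Williams basis.

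**2020 Mathematics Subject Classification.** Primary 14M15, 14F08; Secondary 15A66, 81T60.

**Keywords.** Coulomb branch, half-hypermultiplet, perverse coherent sheaf, Clifford algebra, anomaly cancellation.

## 1. Introduction

A four-dimensional $\mathcal N=2$ gauge theory is specified by a group $G$ and a symplectic representation $M$. Its line defects are expected to form a monoidal category. The simple objects should be the Wilson–'t Hooft lines, and the Grothendieck ring should quantize the K-theoretic Coulomb branch [Kap, CW23].

For $M=N\oplus N^*$, Cautis and Williams [CW23] construct such a category from sheaves on the Braverman–Finkelberg–Nakajima space of triples [BFN]. When $M$ has no invariant Lagrangian subspace, there is no space of triples. We construct the category and its basis without one.

Fix a simply connected semisimple complex group $G$, with maximal torus $T$, cocharacter lattice $Y$, weight lattice $P$ and Weyl group $W$. Let $F$ be a torus acting on $M$ by symplectic $G$-automorphisms. Put $D=F\times\mathbb C_u^\times$, where the second factor will rotate loops. We assume
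$$
\tfrac12\sum_{\chi\in\operatorname{wt}M}\langle\chi,\lambda\rangle^2\in2\mathbb Z\qquad(\lambda\in Y).\tag{1.1}
$$
Equivalently, $M$ has even Dynkin index for each simple factor. This is the anomaly cancellation condition of [BDFRT]. Examples without an invariant Lagrangian include the trifundamental of $\mathrm{SL}_2^3$, the bifundamental of $\mathrm{Sp}_{2k}\times\mathrm{Spin}_{2l}$ for $l\geq2$, and the $56$-dimensional representation of $E_7$.

Earlier work on noncotangent matter concerns algebras. Braverman–Dhillon–Finkelberg–Raskin–Travkin define the homological Coulomb branch [BDFRT]. Teleman constructs commutative homological and K-theoretic branches and studies their topological obstructions [Te]. Shen–Su–Xiong quantize branches of separated cotangent type [SSX]. Gaiotto's proposal for canonical bases is developed for cotangent matter [Ga, §3]. To our knowledge, neither a category of line defects nor a positive basis was known for general $M$.

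Our method comes from Tang's treatment of a two-node quiver [Ta]. Tang extends the coefficient sheaves of a matter complex reflexively, obtains the structure maps and their identities by uniqueness on a dense open set, and corrects depth defects by local cohomology. These steps are local and involve only the coefficient sheaves, so they can work where no global matter complex exists.

Write $O_\lambda$ for the orbit of a dominant $\lambda$ in the affine Grassmannian $\mathrm{Gr}$, and $X_\lambda$ for its closure. Let $G_\lambda\subset G$ be the centralizer of $\lambda$, and let $\Pi$ denote parity shift. The main results are as follows.

**Theorem 1.1.** *Under (1.1), the construction of Sections 2–4 gives a finite-length monoidal abelian category $\mathcal{KP}(G,M)$ with biexact product, independent of choices up to monoidal equivalence. Up to $\Pi$ and characters of $D$, its simple objects $\mathcal P_{\lambda,\mu}$ are indexed by a dominant $\lambda\in Y$ and a dominant weight $\mu$ of $G_\lambda$, hence by $(Y\times P)/W$.*

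For each $\lambda$, the origin of the label $\mu$ is fixed only up to a character of $G_\lambda$.

Let $\mathcal K(G,M)$ be the Grothendieck ring modulo $[\Pi E]=[E]$. Choose a $T\times F$-stable Lagrangian decomposition $M=M'\oplus M''$, which always exists, and put
$$
\mathsf E_\nu=\prod_{\chi\in\operatorname{wt}M''}\ \prod_{\langle\chi,\nu\rangle\leq k<0}(1+u^{2k+1}e^\chi)\qquad(\nu\in Y).
$$
Let $\widehat T\to T\times D$ be the squaring isogeny. Obtain $\mathscr R$ from the character ring $R(\widehat T)$ by inverting $1-e^\chi$ whenever $\chi$ has nonzero $T$-component. The difference algebra $\mathscr R\rtimes Y$ has relations $\mathsf U_\nu e^\chi=u^{2\langle\chi,\nu\rangle}e^\chi\mathsf U_\nu$.

**Theorem 1.2.** *The classes $[\mathcal P_{\lambda,\mu}]$ form an $R(D)$-basis of $\mathcal K(G,M)$. Its structure constants are sums of characters with nonnegative integer coefficients. There is an injective ring homomorphism*
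$$
\mathcal K(G,M)\longrightarrow\mathscr R\rtimes Y,\qquad[E]\longmapsto\sum_\nu c_\nu(E)\,\mathsf E_\nu\mathsf U_\nu .
$$
*One has $c_\nu(\mathcal P_{\lambda,\mu})=0$ unless $z^\nu\in X_\lambda$, and*
$$
c_\lambda(\mathcal P_{\lambda,\mu})=\frac{\eta_\lambda\operatorname{ch}V_\mu}{\prod_{\gamma\in\operatorname{wt}T^*_{z^\lambda}O_\lambda}(1-e^\gamma)}.\tag{1.2}
$$
*Here $V_\mu$ is the irreducible $G_\lambda$-module and $\eta_\lambda$ is a signed monomial independent of $\mu$. The ring $\mathcal K(G,M)/(u-1)$ is a commutative domain.*

**Theorem 1.3.** *Let $M=N\oplus N^*$, and let $F$ be the scaling torus of $N$. Then $\mathcal K(G,M)$ is isomorphic to the quantized K-theoretic Coulomb branch of $(G,N)$ with a square root of the loop parameter adjoined. The isomorphism matches our simple classes with those of Cautis–Williams.*

Several ideas besides Tang's are borrowed. Attaching a category to a difference of generating functions of Lagrangians is an idea of Kapustin–Rozansky–Saulina [KRS]. A Koszul-dual description by Clifford algebras in cotangent type is announced in [CW23, §1]. Lemma 3.1(b) is a form of the classical Lipschitz lifting [HM]. Deducing exactness of convolution from semismallness follows [BFM]. The new step is the multiplicative gluing in the absence of a polarization.

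Section 2 fixes conventions, and Section 3 carries out the gluing. Section 4 constructs the category and its simple objects. Section 5 proves the localization and comparison theorems. Section 6 states what is not proved.

## 2. Lattice and Clifford conventions

### 2.1. Hecke stacks

Let $V=M((z^{-1}))$, with symplectic form $\omega(v,w)=\operatorname{Res}\omega_M(v,w)\,dz$. Let $u$ act on $Mz^k$ by $u^{2k+1}$. Set
$$
\mathcal G=G[z^{\pm1}]\rtimes D,\qquad\mathcal G_+=G[z]\rtimes D,\qquad\mathrm{Gr}=\mathcal G/\mathcal G_+,\qquad\mathcal H_n=\mathcal G\backslash\mathrm{Gr}^{n+1}.
$$
These are étale sheaves or stacks on complex schemes of finite type. The quotient $\mathrm{Gr}$ is the usual affine Grassmannian, and all its $\mathcal G_+$-orbits have even dimension.

A point of $\mathcal H_n$ gives Lagrangians $L_i=g_iM[z]\subset V$ for $0\leq i\leq n$. Subscripts such as $ij$ and $ijk$ denote pullback along the corresponding projections.

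**Lemma 2.1.** *Use $\mathbb Z/2$ coefficients. Each $\mathcal H_n$ is connected and has $H^1=H^3=0$. The kernel $\widetilde H$ of restriction from $H^2(\mathcal H_1)$ to the diagonal is isomorphic to $H^2(\mathrm{Gr})$. Moreover*
$$
H^2(\mathcal H_n)=H^2(BD)\oplus\bigoplus_{i=1}^n\widetilde H_{i-1,i},\qquad a_{02}=a_{01}+a_{12}\quad(a\in\widetilde H).
$$

*Proof.* The substitution $z\mapsto tz$ contracts $G[z]$ to $G$, which is $2$-connected. Thus $\mathcal H_0=B\mathcal G_+$ has the cohomology of $BD$ in degrees at most three.

The map $\mathcal H_n\to\mathcal H_{n-1}$ is a $\mathrm{Gr}$-bundle with a section, and $\mathrm{Gr}$ is connected and paved by affine spaces. The Leray spectral sequence gives everything except the last identity. By the displayed decomposition, that identity can be checked on the two loci where adjacent points coincide, and there it is immediate. ∎

### 2.2. Transversals

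Work étale locally on a scheme $S\to\mathcal H_n$. A *transversal* is a Lagrangian $\Lambda\subset V_S$ that is complementary to every $L_i$ and lies between $z^{-r}M[[z^{-1}]]_S$ and $z^rM[[z^{-1}]]_S$ for some $r$. Transversals exist locally, since for large $r$ the $L_i$ are determined by Lagrangian subbundles of $\bigoplus_{-r\leq k<r}Mz^k$.

The module $U^\Lambda=V_S/\Lambda$ is locally free of countable rank. Write $v_i$ for the lift of $v\in U^\Lambda$ to $L_i$, and put $q_{ij}(v,w)=\omega(v_i,w_j)$.

A Lagrangian complement $B$ to $\Lambda$ gives coordinates $V_S=B\oplus B^\vee$, with $\omega((b,\xi),(b',\xi'))=\xi'(b)-\xi(b')$. Then $L_i$ is the graph of a symmetric form $q_i$, and $q_{ij}=q_j-q_i$. At a point, the radical of $q_{ij}$ is $L_i\cap L_j$.

Let $A_{ij}^\Lambda$ be the Clifford superalgebra on $U^\Lambda$ with relations $vw+wv=2q_{ij}(v,w)$. It is not completed. The anti-automorphism fixing $U^\Lambda$ is written $a\mapsto a^t$. Since the forms add, the diagonal map induces coassociative homomorphisms
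$$
\Delta^\Lambda:A^\Lambda_{0n}\longrightarrow A^\Lambda_{01}\otimes\cdots\otimes A^\Lambda_{n-1,n}.
$$

For two transversals, identify $U^{\Lambda'}$ and $U^\Lambda$ with $L_i$. A bijective isometry $\varphi$ between their forms $q_{ij}$ is *finitary* if $\varphi-1$ is a finite sum of maps $v\mapsto\omega(v,l)e$ with $e\in L_i$ and $l\in L_j$. Such isometries have determinants, and they are closed under composition and inversion.

### 2.3. Generic perturbation and kernels

On $\mathcal H_n$ the forms $q_{ij}$ are very degenerate, so intertwiners are far from unique. We therefore let the Lagrangians move.

The Lagrangian complements to $\Lambda$ form an affine space $\mathbb L_\Lambda$ over $S$. Its coordinates are the entries of an infinite symmetric matrix. Those complementary also to $\Lambda'$ form a principal open subset, which is also open in $\mathbb L_{\Lambda'}$.

Let $\mathcal O^\sharp$ be the inverse image of the étale structure sheaf of $\mathbb L_\Lambda^{n+1}$ along the section $(L_0,\dots,L_n)$. It is independent of $\Lambda$, functorial in $S$, and augmented to $\mathcal O_S$. Its stalks are strictly henselian and flat over the polynomial coordinate ring. **Throughout Section 3, the $L_i$ are the universal Lagrangians over $\mathcal O^\sharp$.**

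A homogeneous unit $g$ of a Clifford algebra is *unitary* if $g^tg=1$. A *kernel* from $A$ to $A'$ is an $(A',A)$-superbimodule together with a homogeneous free left generator $p$, specified locally up to a unitary element of $A'$. We require that the homomorphism $f$ defined by $pa=(-1)^{|p||a|}f(a)p$ commute with $t$.

Every such homomorphism defines a kernel. Kernels have compositions and external products, given by tensor products of bimodules. A kernel $Q$ acts on modules by $\operatorname{Hom}_{A'}(Q,-)$. Locally and up to parity, this is restriction along $f$.

## 3. Changes of transversal and anomaly cancellation

### 3.1. Generic uniqueness

**Lemma 3.1.** *(a) A homogeneous element that supercommutes with the image of $\Delta^\Lambda$ is a scalar.*

*(b) For a finitary self-isometry $\varphi$ of $(U^\Lambda,q_{ij})$, there is locally a unitary $g$ with $gv=(-1)^{|g|}\varphi(v)g$ and $\det\varphi=(-1)^{|g|}$.*

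*Proof.* Let $E\subset U^\Lambda$ be spanned by finitely many basis vectors, and consider
$$
U^\Lambda\longrightarrow(E^*)^n,\qquad v\longmapsto\bigl(q_{i-1,i}(v,-)|_E\bigr)_i.\tag{3.1}
$$
On $n\operatorname{rk}E$ basis vectors outside $E$, this map has a square matrix of independent variables. Its determinant is a nonzerodivisor in $\mathcal O^\sharp$ and annihilates the cokernel of (3.1).

An element as in (a) belongs to $\mathrm{Cl}(E^n)$ for some $E$. Supercommutation with $\Delta^\Lambda(v)$ is twice the contraction with (3.1). Hence all contractions kill the element, and it is a scalar.

For (b), write $q=q_{ij}$ and $\varphi=1+aq$ with $a\in E\otimes E$. Cancelling the nonzerodivisor in the isometry equation gives $a+a^T+a^Tq|_Ea=0$.

Embed $E$ in the nondegenerate quadratic module $H=E\oplus E^*$ with matrix $\left(\begin{smallmatrix}q|_E&1\\1&0\end{smallmatrix}\right)$. The same tensor $a$ defines an orthogonal transformation $1+aq_H$. It fixes $E^\perp$ and has determinant $\det\varphi$. Lift it locally to $g\in\mathrm{Pin}(H)$. Since $g$ supercommutes with $E^\perp$, it lies in $\mathrm{Cl}(E)$.

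The required equation for $v$ is an identity in $\mathrm{Cl}(E)$ that depends only on $q(v,-)|_E$. Every functional on $E$ comes from a vector of $H$, so the equation holds for all $v\in U^\Lambda$. ∎

### 3.2. The elementary change

**Lemma 3.2.** *For transversals $\Lambda,\Lambda'$ there are locally finitary isometries $\varphi_{ij}:(U^{\Lambda'},q'_{ij})\to(U^\Lambda,q_{ij})$ and even unitary elements $J_{ijk}$, for $i<j<k$, such that*
$$
J_{ijk}\cdot\Delta^\Lambda\varphi_{ik}(v)=(\varphi_{ij}\otimes\varphi_{jk})\Delta^{\Lambda'}(v)\cdot J_{ijk}.\tag{3.2}
$$

*Proof.* Take for $B$ the unperturbed $L_0$. Then $\Lambda'$ is the graph of a tensor $\sigma\in\operatorname{Sym}^2E$, with $E\subset B$ of finite rank. Choose a basis of $\operatorname{Sym}^2E$ consisting of squares. Pass from $0$ to a general constant tensor $\sigma_0$, and then to $\sigma$, changing one coordinate at a time.

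Near a given point, every intermediate graph is a transversal. Indeed, each such condition on $\sigma_0$ is open, and it holds either at $\sigma_0=0$ or at the value of $\sigma$. The assertion is stable under composition. So we may assume $\Lambda'=\tau^{-1}\Lambda$, where
$$
\tau(b,\xi)=(b+t\xi(e)e,\ \xi).
$$

Put $\beta_i=q_i(e,-)$ and $n_i=q_i(e,e)$. Transversality says that $1+tn_i$ is a unit. Choose square roots $\rho_i$ of these units, taking equal values at the given point whenever their squares agree there. Then all $\rho_i+\rho_j$ are units.

In the coordinates given by $\tau$, the new forms are $q_i'=q_i-t\beta_i^2/\rho_i^2$. Define
$$
\varphi_{ij}(b)=b+\gamma_{ij}(b)e,\qquad\gamma_{ij}=-t\,\frac{\beta_i/\rho_i+\beta_j/\rho_j}{\rho_i+\rho_j}.
$$
The identities below can be checked with $t$ an indeterminate. After multiplication by $t$, the isometry equation reads
$$
(\gamma_{ij}\rho_j+t\beta_j/\rho_j)^2=(\gamma_{ij}\rho_i+t\beta_i/\rho_i)^2 .
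$$
It holds because the two brackets have sum zero. After identifying both spaces with $L_i$, the map becomes
$$
b\longmapsto b-\frac{t\,q_{ij}(e,b)}{\rho_j(\rho_i+\rho_j)}\,e.
$$
It has determinant $\rho_i/\rho_j$ and is finitary.

Write $(i,j,k)=(0,1,2)$, and let $e_1,e_2$ be the copies of $e$ in the two tensor factors. Set
$$
J=1+c\,e_1e_2,\qquad c=\frac t{(\rho_0+\rho_1)(\rho_1+\rho_2)}.
$$
The difference of the two sides of (3.2) is
$$
\begin{aligned}
&\bigl[2c(\beta_2-\beta_1)+\gamma_{02}-\gamma_{01}+c(n_2-n_1)(\gamma_{02}+\gamma_{12})\bigr]e_1\\
-{}&\bigl[2c(\beta_1-\beta_0)-\gamma_{02}+\gamma_{12}+c(n_1-n_0)(\gamma_{02}+\gamma_{01})\bigr]e_2 .
\end{aligned}
$$
On substituting $t(n_j-n_i)=\rho_j^2-\rho_i^2$, the coefficient of each $\beta_i$ vanishes in both brackets. Finally
$$
J^tJ=\frac{2\rho_1(\rho_0+\rho_2)}{(\rho_0+\rho_1)(\rho_1+\rho_2)}
$$
is a unit. Dividing $J$ by a square root of it makes $J$ unitary. ∎

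Now choose separate transversals for $(L_0,L_n)$ and for each pair $(L_{i-1},L_i)$. Call a kernel from $A_{0n}$ to $\bigotimes_iA_{i-1,i}$ *admissible* if, locally and up to parity, it is the kernel of
$$
(\varphi_1\otimes\cdots\otimes\varphi_n)\circ\Delta^\Lambda\circ\varphi_0
$$
for a common transversal $\Lambda$ and finitary isometries $\varphi_i$. Let $\mathfrak P$ be the stack of $\mathbb Z/2$-graded $\mu_2$-torsors.

**Proposition 3.3.** *Admissible kernels form a $\mathfrak P$-torsor: they exist locally, any two are locally isomorphic after a unique parity shift, and their automorphisms are $\pm1$. Composites of admissible kernels are admissible.*

*Proof.* Lemma 3.2 gives existence. By Lemma 3.1(b), changing the $\varphi_i$ changes the local isomorphism class at most by parity. Lemma 3.2, applied to the successive binary factors of $\Delta$, gives independence of $\Lambda$. Lemma 3.1(a) determines the automorphisms and excludes an isomorphism $Q\simeq\Pi Q$. To compose kernels, represent all of them using one common transversal and apply coassociativity. ∎

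### 3.3. Global gluing

Transversals, admissible kernels with $n=1$, and their isomorphisms generate a $2$-gerbe on $\mathcal H_1$. Its homotopy sheaves are $\pi_1=\mathbb Z/2$ and $\pi_2=\mu_2$. A section is called a *Clifford datum*. It is a system of local Clifford algebras, coherently glued by admissible kernels.

Proposition 3.3 remains valid for kernels between Clifford data. We use the classification of gerbes by $H^2$ and of Eilenberg–MacLane $2$-gerbes by $H^3$ [Lu, §7.2.2].

**Proposition 3.4.** *A Clifford datum $\mathcal A$ on $\mathcal H_1$ exists if and only if (1.1) holds. It can then be chosen with an admissible kernel $\mathsf m$ from $\mathcal A_{02}$ to $\mathcal A_{01}\otimes\mathcal A_{12}$. For each such $\mathsf m$, there is exactly one isomorphism $\alpha$ between its two composites on $\mathcal H_3$ that satisfies the pentagon identity.*

*Proof.* **The datum.** The first obstruction is the $\mathbb Z/2$-gerbe of transversals and isomorphism classes of admissible kernels. We identify it.

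Let $p_\Lambda:L_0\to L_1$ be projection along $\Lambda$. If $\Lambda'$ is the graph of $\sigma$ relative to $L_0$, then $r=p_\Lambda^{-1}p_{\Lambda'}=(1-\sigma q)^{-1}$, where $q=q_{01}$. A finitary isometry $\varphi=1+aq$ satisfies $q(\varphi v,\varphi w)=q(v,rw)$. The generic form $q$ is injective, so $(1+a^Tq)(1+aq)=r$ and $(\det\varphi)^2=\det r$.

On the unperturbed family, $p_\Lambda$ is the identity on $L_0\cap L_1$. It therefore trivializes the relative determinant line $\mathcal D=\det(L_1:L_0)$, with transition functions $\det r$. By Lemma 3.1, the assignment
$$
\Pi^\epsilon(\text{kernel of }\varphi)\longmapsto(-1)^\epsilon\det\varphi
$$
is well defined and multiplicative. It identifies our gerbe with the gerbe of square roots of $\mathcal D$.

The line $\mathcal D$ is trivial on the diagonal. On the Schubert curve of each simple factor, its degree is the Dynkin index of $M$ up to sign [KNR]. These curves form a basis of $H_2(\mathrm{Gr})$. By Lemma 2.1, the first obstruction thus vanishes exactly under (1.1). The second lies in $H^3(\mathcal H_1,\mu_2)=0$.

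**The product.** Since $H^1(\mathcal H_2,\mathbb Z/2)=0$, the only obstruction to $\mathsf m$ is a class $c\in H^2(\mathcal H_2,\mu_2)$. Composition of kernels computes the ternary obstruction in two ways, giving
$$
c_{012}+c_{023}=c_{123}+c_{013}.
$$
Write $c=c_0+a_{01}+b_{12}$ as in Lemma 2.1. The equation becomes $a_{01}+b_{23}=0$, so $a=b=0$. Twisting $\mathcal A$ by the gerbe $c_0\in H^2(BD,\mu_2)$ adds $3c_0$ to $c$ and removes the obstruction.

**The associator.** The two composites differ by a graded $\mu_2$-torsor on $\mathcal H_3$, which is trivial apart from its parity. At the base point, $\mathsf m\simeq\Pi^\epsilon\Delta$ for some $\epsilon$. Both composites have parity $2\epsilon$ there, so an isomorphism $\alpha$ exists. It is unique up to sign.

The pentagon defect is an automorphism of an admissible kernel on the connected stack $\mathcal H_4$, hence a single sign. Replacing $\alpha$ by $-\alpha$ reverses that sign. ∎

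## 4. Saturation and the simple objects

### 4.1. Modules and convolution

Specialize along $\mathcal O^\sharp\to\mathcal O$. For a stack $\mathcal X\to\mathcal H_1$, let $\mathsf D(\mathcal X)$ be the limit, over schemes mapping to $\mathcal X$, of the derived $\infty$-categories of quasi-coherent $\mathcal A$-supermodules.

In a chart, an object has an underlying complex of $\mathcal O$-modules, which we call its *coefficient complex*. These complexes need not glue. They are, however, locally isomorphic on overlaps up to parity. Coherence, supports and depth are therefore well defined.

Let $\operatorname{Coh}(X_\lambda)\subset\mathsf D(\mathcal G_+\backslash X_\lambda)$ consist of the objects with bounded coherent coefficients. In the simplicial presentation of this quotient, every vertex map to $X_\lambda$ is flat. Hence standard truncation, local cohomology along invariant closed sets, and equivariant pushforward are computed on coefficients, by flat base change.

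For $E\in\operatorname{Coh}(X_\lambda)$ and $E'\in\operatorname{Coh}(X_\kappa)$, set
$$
E\odot E'=\operatorname{Hom}(\mathsf m,E_{01}\otimes E'_{12}),\qquad E*E'=R\pi_*(E\odot E').
$$
Here $\pi:X_\lambda\mathbin{\widetilde\times}X_\kappa\to X_{\lambda+\kappa}$ is the convolution map. Over a chart of the target, $E\odot E'$ is an ordinary complex of modules over the pulled-back algebra. Its coefficients are locally $E\boxtimes E'$. Since $\pi$ is proper, $E*E'$ is coherent.

Pass to the colimit along the closed embeddings of the $X_\lambda$. Flat base change and the projection formula express iterated products as pushforwards from $\mathcal H_3$ and $\mathcal H_4$. Thus $\alpha$ gives an associator satisfying the pentagon.

To construct a unit, consider pairs $(I,\iota)$ on the diagonal, where $I$ is a module of $\mathcal O$-rank one killed by $L_0$, and $\iota:I\odot I\simeq I$. Such pairs exist locally and are unique up to unique isomorphism, so they glue. Convolution with $I$ on either side is locally the identity up to parity, hence an equivalence. This is a unit in the sense of [EGNO, Definition 2.1.1].

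### 4.2. Depth conditions

Work on a fixed Schubert variety $X$. For even $k\geq0$, let $Z_k$ be the union of its orbits of dimension at most $k$. Let $f$ be an integer-valued function with $f(k-2)-f(k)\in\{0,1,2\}$.

**Lemma 4.1.** *The conditions*
$$
\begin{aligned}
E\in\mathsf D_f^{\leq0}&\iff H^i(E)\text{ vanishes along each orbit }O\text{ with }i>f(\dim O),\\
E\in\mathsf D_f^{\geq0}&\iff R\Gamma_{Z_k}E\text{ lies in degrees }\geq f(k)\text{ for all }k
\end{aligned}
$$
*define a t-structure on bounded objects, and it restricts to $\operatorname{Coh}(X)$.*

*Proof.* The first assertion is the construction of a t-structure from a filtration by supports [Kas]. Let $Z^i$ be the closed union of the orbits with $f\geq i$. For increasing $i$, replace $E$ by the cone of $\tau^{\leq i}R\Gamma_{Z^i}E\to E$. The result is $\tau_f^{>0}E$. Orthogonality follows from the adjunction for $R\Gamma_{Z^i}$. All these operations commute with taking coefficients.

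For coherence, extend $f$ to odd integers so that consecutive values drop by zero or one. Then $x\mapsto f(\dim\overline{\{x\}})$ is a monotone and comonotone perversity. By [AB], the corresponding stalk and depth bounds define an étale-local t-structure on nonequivariant bounded coherent complexes.

In a chart, let $K'\to K\to K''$ be the resulting truncation triangle of the coefficient complex. The supports of the $H^i(K')$ are independent of the chart and stable under $\mathcal G_+(\mathbb C)$. They are therefore unions of orbits, so $K'$ satisfies our upper bound. At every point of $Z_k$, the depth of $K''$ exceeds $f(k)$, so $K''$ satisfies our strict lower bound. By uniqueness of truncation triangles, $K'$ and $K''$ are the coefficients of our truncations. They are coherent. ∎

Define $\mathcal{KP}(G,M)$ as the colimit of the hearts for $f(k)=-k/2$. Let $\mathbb D$ be Grothendieck duality on coefficients. By local duality and invariance of supports, membership in this heart is equivalent to
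$$
\dim\operatorname{Supp}H^i(E)\leq-2i,\qquad\dim\operatorname{Supp}H^i(\mathbb DE)\leq-2i\quad\text{for all }i.\tag{4.1}
$$

### 4.3. Modules on one orbit

**Lemma 4.2.** *Up to parity, the simple equivariant coherent modules on $O_\lambda$ correspond to the irreducible representations of $G_\lambda\times D$. Their fibers have the form $S_\lambda\otimes V_\mu$, with $S_\lambda$ a fixed spinor module.*

*Proof.* Affine root subgroups give local sections of the orbit map. Thus equivariant modules correspond to finite-dimensional modules at $z^\lambda$ that are equivariant for its stabilizer $\Gamma$.

The radical $L_0\cap L_1$ acts by odd supercentral operators. It generates a nilpotent ideal on each such module, preserved by admissible kernels, and so it kills every simple object. The remaining nondegenerate form has rank
$$
\sum_{\chi\in\operatorname{wt}M}\max(\langle\chi,\lambda\rangle,0)\equiv\tfrac12\sum_\chi\langle\chi,\lambda\rangle^2\equiv0\pmod2.
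$$
Its modules are $S_\lambda\otimes C$, with $C$ a super vector space. Since $\Gamma$ is connected, equivariance is an action on $C$ of a central extension of $\Gamma$ by $\mathbb G_m$.

Conjugation by the cocharacter $u\mapsto(u^{-\lambda},u)$ contracts $\Gamma$ to $G_\lambda\times D$. Write $\Gamma=(G_\lambda\times D)\ltimes R$ accordingly. The extension splits over $G_\lambda\times D$, whose derived group is simply connected. Each element of $R$ has a unique lift contracting to $1$, and this extends the splitting to $\Gamma$.

For $r\in R$, the operator $r-1$ strictly raises the weights of the cocharacter. Hence $R$ acts trivially on a simple representation. ∎

### 4.4. The boundary correction

**Proposition 4.3.** *Each simple module $\mathcal E$ on $O_\lambda$ has a unique simple extension in $\mathcal{KP}(G,M)$ with support $X_\lambda$. Every object has a finite filtration by such extensions.*

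*Proof.* Put $d=\dim O_\lambda$ and $Z=Z_{d-2}$. Define $f^\pm(k)=-k/2\pm1$ for $k<d$, and $f^\pm(k)=-k/2$ for $k\geq d$. Lemma 4.1 applies to both functions. If $E'\in\mathsf D_{f^+}^{\geq0}$, then $R\Gamma_ZE'\in\mathsf D_{f^-}^{\geq2}$. Consequently
$$
\operatorname{Hom}(E,E')=\operatorname{Hom}_{X\setminus Z}(E,E')\qquad(E\in\mathsf D_{f^-}^{\leq0},\ E'\in\mathsf D_{f^+}^{\geq0}).\tag{4.2}
$$

Let $\mathcal E^{\mathrm{sat}}$ be the underived pushforward of $\mathcal E$ to $X_\lambda$. This variety is normal and its boundary has codimension at least two. Thus the coefficients of $\mathcal E^{\mathrm{sat}}$ are coherent reflexive sheaves. The Clifford action, the gluing and the equivariance extend by functoriality and flat base change. Define
$$
\operatorname{IC}(\mathcal E)=\tau_{f^+}^{\geq0}\bigl(\mathcal E^{\mathrm{sat}}[d/2]\bigr).
$$

The shifted saturation lies in $\mathsf D_{f^-}^{\leq0}$. The part removed by truncation is supported on $Z$, so its shift by one also lies in $\mathsf D_{f^-}^{\leq0}$. Hence
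$$
\operatorname{IC}(\mathcal E)\in\mathsf D_{f^-}^{\leq0}\cap\mathsf D_{f^+}^{\geq0}.
$$
This object is in the heart and has no nonzero subobject or quotient supported on $Z$. Its open restriction is simple, so it is simple.

Now let $E$ be any object of the heart supported on $Z_d$. Induct on $d$, and then on the total generic length along the $d$-dimensional orbits. Truncation for $f^+$ gives an exact sequence in the heart
$$
0\to K\to E\to E^+\to0,
$$
with $K$ supported on $Z$ and $E^+\in\mathsf D_{f^+}^{\geq0}$.

If $E^+\neq0$, its restriction away from $Z$ has a simple subobject $\mathcal E[d/2]$. The module $\mathcal E$ is killed by the ideal of its orbit. By (4.2), its inclusion extends to a monomorphism $\operatorname{IC}(\mathcal E)\to E^+$. Induction applies to $K$ and to the cokernel. This gives the filtration, and uniqueness follows. ∎

### 4.5. Proof of Theorem 1.1

Lemma 4.2 and Proposition 4.3 give finite length and the simple objects.

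For exactness, recall that the fiber of $O_\lambda\mathbin{\widetilde\times}O_\kappa$ over a point of $O_\nu$ has dimension at most $\frac12(\dim O_\lambda+\dim O_\kappa-\dim O_\nu)$ [MV, Lemma 4.4]. Let $E,E'$ satisfy (4.1). Then $H^i(E\odot E')$ is supported on strata of dimension at most $-2i$. Thus $R^j\pi_*H^i(E\odot E')$ is supported in dimension at most $-2(i+j)$.

This proves the first bound in (4.1) for $E*E'$. Duality commutes with external products and proper pushforward, which gives the second. So convolution preserves the heart and is biexact.

Finally, compare two choices $(\mathcal A,\mathsf m)$ and $(\mathcal A',\mathsf m')$. The obstruction $e\in H^2(\mathcal H_1,\mu_2)$ to an admissible kernel between the data satisfies $e_{02}=e_{01}+e_{12}$, so $e\in\widetilde H$. Such a class is the reduction of $c_1(\mathcal L)$ for a multiplicative line bundle $\mathcal L$ coming from a Kac–Moody central extension [LS].

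Twisting $\mathcal A'$ by the gerbe of square roots of $\mathcal L$ does not change the monoidal category, since we can tensor with the tautological root. We may therefore assume $e=0$ and identify the data. By Lemma 2.1, $\mathsf m$ and $\mathsf m'$ then differ at most by parity. A parity shift of the identification removes this difference. The associators agree by the uniqueness in Proposition 3.4. ∎

## 5. Operator localization and the cotangent comparison

### 5.1. Polarized families

**Lemma 5.1.** *Suppose the structure group of a family preserves a Lagrangian decomposition $M=M'\oplus M''$, so that $L_i=L_i'\oplus L_i''$. The algebras $\mathrm{Cl}(L_i'\oplus L_j'')$, with pairing $\omega$, define Clifford data with a global admissible product kernel.*

*For this kernel, let $E$ be coherent and $\mathbb Z$-graded, with $L_0'$ and $L_1''$ acting in degrees $1$ and $-1$. Then the coefficient complex of $E\odot E'$ has a finite filtration with associated graded $E_{01}\otimes E'_{12}$.*

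*Proof.* Use transversals that respect the decomposition. Replace $\mathcal O^\sharp$ by its quotient $\mathcal O^\flat$ parametrizing decomposed Lagrangians. The argument for (3.1) still applies, with basis vectors taken from both summands, so Proposition 3.3 holds over $\mathcal O^\flat$. Restriction of admissible kernels is a map of $\mathfrak P$-torsors, hence an equivalence. It therefore suffices to work over $\mathcal O^\flat$.

The map $v\mapsto(v_i',v_j'')$ is an isometry $U^\Lambda\simeq L_i'\oplus L_j''$. The resulting transition maps are the identity on $L_i'$ and $p_\Lambda^{-1}p_{\Lambda'}$ on $L_i''$. They are finitary and form a strict cocycle.

For $v'\in L_0'$ and $w''\in L_2''$, the coproduct is
$$
v'\mapsto(v',pv'),\qquad w''\mapsto(pw'',w''),
$$
where $p$ is projection to $L_1$ along $\Lambda$. A change of transversal changes $p$ by a map
$$
v\mapsto\sum_s\bigl(\omega(v,l_s'')l_s'+\omega(v,l_s')l_s''\bigr),\qquad l_s'\in L_1',\quad l_s''\in L_1''.
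$$
On the coproduct, this is conjugation by $\exp(-\frac12\sum_sl_s''\otimes l_s')$. These exponentials are unitary, commute with one another, and form a cocycle. They therefore glue the product kernels. Each is the identity plus terms that lower the degree in $E$, which gives the filtration. ∎

### 5.2. Proof of Theorem 1.2

Freeness and positivity follow from Theorem 1.1. For the embedding we adapt fixed-point localization [Th]. All Grothendieck groups below are taken modulo parity.

**The fixed points.** Pull the construction back to the copies of $B\widehat T$ at the points $z^\nu$ and at tuples of such points. The squaring isogeny kills $H^2(B(T\times D),\mu_2)$, and $H^1$ with these coefficients vanishes. Thus $\mathcal A$ is isomorphic there to the datum of Lemma 5.1, and the two product kernels agree up to parity.

The Grothendieck group at $z^\nu$ is free over $R(\widehat T)$ on the class $r_\nu$ of
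$$
\textstyle\bigwedge^\bullet\bigl(L_1''/(L_0''\cap L_1'')\bigr).
$$
This module has character $\mathsf E_\nu$. Translation by $z^\nu$ sends $e^\chi$ to $u^{2\langle\chi,\nu\rangle}e^\chi$. By Lemma 5.1, the injective map $r_\nu\mapsto\mathsf E_\nu\mathsf U_\nu$ respects convolution.

**Localization.** We claim that the $r_\nu$ form a basis for the Grothendieck group of $\widehat T$-equivariant coherent modules on $X$, after extension of scalars to $\mathscr R$.

Suppose the support of a module $E$ has a component of positive dimension. The $T$-fixed points are isolated. So a very ample equivariant line bundle has two eigensections that are nonzero on this component and whose weights $\chi,\chi'$ have different $T$-components. Multiplication by them shows that
$$
[E]-e^\chi[E(-1)]\quad\text{and}\quad[E]-e^{\chi'}[E(-1)]
$$
come from smaller supports. The same then holds for $(e^{\chi'}-e^\chi)[E]$. Noetherian induction and dévissage prove spanning.

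For independence, intersect $X$ with the big cell centered at $z^\nu$. Choose eigenfunctions, with weights $\gamma_s$ of nonzero $T$-component, whose only common zero is $z^\nu$. Tensor with their Koszul complex, take the class of the resulting finite-length cohomology, and divide by $\prod_s(1-e^{\gamma_s})$. This operation fixes $r_\nu$ and kills the other generators, proving the claim.

Define $c_\nu$ by $[E]=\sum_\nu c_\nu(E)r_\nu$.

**Multiplicativity.** The product $E*E'$ is defined when the first factor is only $\widehat T$-equivariant, and it is $R(\widehat T)$-linear in that factor. Hence
$$
[E*E']=\sum_\nu c_\nu(E)\,r_\nu*[E'].
$$
The operation $r_\nu*-$ needs only $\widehat T$-equivariance of the second factor. It is semilinear for the shift $\mathsf U_\nu$. Expanding $[E']$ therefore reduces multiplicativity to the case of fixed points.

**Triangularity.** Near $z^\lambda$, the object $\mathcal P_{\lambda,\mu}$ is a shifted vector bundle on the smooth orbit. By Lemma 4.2, its fiber has class a monomial times $\operatorname{ch}V_\mu\cdot r_\lambda$. The Koszul calculation gives (1.2), and the support assertion is clear.

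In any linear relation among the images, choose a maximal $\lambda$. Independence of the characters $\operatorname{ch}V_\mu$ forces its coefficients to vanish. This proves injectivity.

The denominators of $\mathscr R$ and the factors $\mathsf E_\nu$ remain nonzero at $u^{1/2}=1$. The same argument therefore embeds $\mathcal K(G,M)/(u-1)$ in the group algebra of $Y$ over a commutative domain. ∎

### 5.3. Proof of Theorem 1.3

Take the data of Lemma 5.1 with $M'=N$ and $M''=N^*$. Coefficient complexes are now globally defined, and $F$ supplies the required grading. Taking coefficients thus gives a ring homomorphism
$$
\Psi:\mathcal K(G,M)\to\mathcal K(G,0)=K^{G[[z]]\rtimes D}(\mathrm{Gr}).
$$
The equality holds because restriction from $G[[z]]$ to $G[z]$ is monoidal and bijective on simple objects.

On $O_\lambda$, put $I=L_0'/(L_0'\cap L_1')$. The simple modules are $\bigwedge^\bullet I^*\otimes V_\mu$. The strict bounds of Proposition 4.3 are bounds on coefficients, so
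$$
\Psi[\mathcal P_{\lambda,\mu}]=\sum_l\bigl[\operatorname{IC}\bigl(\textstyle\bigwedge^lI^*\otimes V_\mu\bigr)\bigr].\tag{5.1}
$$
Restriction to a maximal orbit shows that $\Psi$ is injective.

We recall the facts needed from [CW23]. At a finite stage, the space of triples is the derived zero locus $i:\mathcal R\hookrightarrow X\times N_r$ of a fiberwise linear section of a vector bundle $Q$ on $X$, where $N_r=N[z]/z^r$. Let $\sigma$ be the zero section. The Koszul-perverse t-structure is characterized by t-exactness of $\Phi=\sigma^*i_*$. Here the perverse t-structure on $X$ is regraded by scaling weight, so that tensoring with $N_r^*[1]$ or $Q^*[1]$ is t-exact. On its open orbit, a simple object is a shift of $V_\mu$ pulled back to the classical zero locus.

On K-theory, $\Phi$ is an injective ring homomorphism; see [BFN, §5] and [FT, §8]. Those references use the other zero section, which is exchanged with ours by inversion.

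The two adjoints of $\Phi$ differ from $i^*\sigma_*$ by t-exact shifted determinant twists. Moreover, $\Phi i^*\sigma_*K$ is filtered by the objects
$$
\textstyle\bigwedge^aQ^*[a]\otimes\bigwedge^bN_r^*[b]\otimes K.
$$
Both adjoints therefore preserve the hearts, and they preserve supports in $X$. By adjunction, the image under $\Phi$ of a simple object has no boundary subobject or quotient. It is thus the intermediate extension of its open restriction $\bigoplus_l\bigwedge^lI^*[l]\otimes V_\mu$. For adjoint matter and $\mu=0$, this formula appears in [Li].

Undoing the regrading is a ring automorphism, and it turns this class into (5.1). The two injective homomorphisms consequently have the same image and match the simple classes. ∎

## 6. Remaining questions

The construction covers every anomaly-free representation of a simply connected semisimple group. For other global forms Lemma 2.1 fails, and further obstructions have to be considered, as in [Te].

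We have not proved rigidity or constructed renormalized $r$-matrices, both of which are available in cotangent type [CW23]. Theorem 1.3 compares rings with their bases and does not assert an equivalence of categories. For noncotangent $M$, we have not compared $\mathcal K(G,M)/(u-1)$ with Teleman's model. The bar and orthonormality axioms of [Ga] also remain to be checked for this basis.
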